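\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\GG{{\mathbb G}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\Acal{{\mathcal A}}
\def\Ccal{{\mathcal C}}
\def\Kcal{{\mathcal K}}
\def\Pcal{{\mathcal P}}
\def\Ucal{{\mathcal U}}
\def\Xcal{{\mathcal X}}
\def\Wsf{{\mathsf W}}
\def\Xsf{{\mathsf X}}
\def\hhat{{\hat h}}
\def\Kbar{{\bar K}}
\def\Lbar{{\bar L}}
\def\Hbar{{\bar H}}
\def\Mbar{{\bar M}}
\def\Dbar{{\bar\Delta}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Logarithmic Equidistribution in Higher Dimension]{Logarithmic Equidistribution of Preperiodic Points in Higher Dimension with Applications to Integral Points}
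\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve in characteristic zero. We consider dynamical systems over $K$ which are products of an abelian variety with any number of rational maps of $\PP^1$. We prove that at every place of $K$, the Galois orbits of a generic sequence of preperiodic points equidistribute against functions with logarithmic singularities along an arbitrary divisor. We also prove the function field analogue of Ih's conjecture for these systems, in every dimension: the preperiodic points which are $S$-integral with respect to a divisor of positive canonical height are not Zariski dense. No hypothesis is placed on the maps or on the position of the divisor relative to their Julia sets. The proof uses entropy estimates and Brownian motion on preperiodic curves in place of diophantine approximation.
\end{abstract}

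\maketitle

\section{Introduction}

\subsection{The logarithmic equidistribution theorem}

Let $B$ be a smooth projective curve over an algebraically closed field $k$ of characteristic zero, and let $K=k(B)$. The places $v$ of $K$ are the closed points of $B$, and $|\cdot|_v=e^{-\ord_v(\cdot)}$. A {\em split system} over $K$ is a pair
\begin{equation*}
X=A\times(\PP^1)^q, \hskip1cm f=([2],f_1,\dots,f_q),
\end{equation*}
where $A/K$ is an abelian variety and the $f_i\in K(z)$ are rational maps of degrees $d_i\geq2$. The degrees need not be equal. We allow $A=0$ or $q=0$, provided that $n=\dim X\geq1$. A point is preperiodic when its first coordinate is torsion and the others are preperiodic for the $f_i$.

Let $L$ be the exterior product of a symmetric ample line bundle on $A$ with $\mathcal O(1,\dots,1)$. Let $\Lbar$ be $L$ with the product of the canonical metrics of the factors. At each place $v$ we have the canonical probability measure $\mu_v=c_1(\Lbar)_v^n/L^n$ on the Berkovich space $\Xsf_v$ of $X$. We write $O(P)$ for the Galois orbit of $P\in X(\Kbar)$. A sequence in $X(\Kbar)$ is {\em generic} if each proper closed subvariety contains only finitely many of its terms.

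By the theorem of Faber \cite{Faber} and Gubler \cite{Gubler}, the orbits of a generic sequence of preperiodic points equidistribute with respect to $\mu_v$ against continuous functions. Questions about integral points call for unbounded test functions, namely the local heights $\lambda_{D,v}=-\log\|s_D\|_v$. Here $D$ is an effective divisor, $s_D$ is its canonical section, and $\|\cdot\|_v$ is any continuous metric on $\mathcal O(D)$. Our main result allows all of these.

\begin{thm}\label{LogThm}
Let $(X,f)$ be a split system over $K$, and let $(P_m)$ be a generic sequence of preperiodic points in $X(\Kbar)$. For every effective divisor $D$ on $X$ and every place $v$ of $K$,
\begin{equation*}
\lim_{m\to\infty}\frac{1}{|O(P_m)|}\sum_{P\in O(P_m)}\lambda_{D,v}(P)=\int\lambda_{D,v}\,d\mu_v.
\end{equation*}
\end{thm}

Unlike ordinary equidistribution, this fails for points of small height. The following example imitates those of Autissier \cite{Autissier} and Baker--Ih--Rumely \cite{BIR}. Take $K=k(t)$, $f(z)=z^2$ and $D=(t)$, and let $x_m^m(x_m-t)=1$. Then $x_m$ has height $1/(m+1)$. The norm of $x_m-t$ is $\pm1$, whereas $\int\log|z-t|_\infty\,d\mu_\infty=1$.

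\subsection{The intersection theorem}

Define the canonical height of an effective divisor by $\hhat(D)=(\Lbar^n\cdot D)/L^n\geq0$. Fix a projective model of $X$ over $B$, and let $S$ be a finite set of places. We call $P\in X(\Kbar)$ {\em $S$-integral with respect to $D$} if the closures of $P$ and $D$ in the model are disjoint over $B\setminus S$. When the model is smooth over $B\setminus S$ and $P\notin D$, let $I_S(P,D)$ be the intersection number of these closures over $B\setminus S$, divided by $[K(P):K]$.

\begin{thm}\label{IntThm}
Let $(X,f)$ and $D$ be as in Theorem~\ref{LogThm}. If $S$ is sufficiently large, then every generic sequence $(P_m)$ of preperiodic points satisfies
\begin{equation*}
\lim_{m\to\infty}I_S(P_m,D)=\hhat(D).
\end{equation*}
\end{thm}

\subsection{The non-density of $S$-integral preperiodic points}

Over a number field, Ih conjectured that the torsion points of an abelian variety which are $S$-integral with respect to a non-special divisor are not Zariski dense, and he made the corresponding conjecture for preperiodic points of rational maps; see \cite{BIR} $\S$3 and also \cite{GrantIh}. The next theorem is a common generalization of the two statements over $K$.

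\begin{thm}\label{IhThm}
Let $(X,f)$ be a split system over $K$, and let $D$ be an effective divisor with $\hhat(D)>0$. For every model and every finite set $S$ of places, the preperiodic points which are $S$-integral with respect to $D$ are not Zariski dense in $X$.
\end{thm}

We record three special cases.

\begin{cor}\label{IhCor}
Let $S$ be a finite set of places of $K$.
\begin{itemize}
\item[(a)] Let $f_1,f_2\in K(z)$ have degree at least $2$, and suppose that their canonical measures differ at some place. Consider the pairs $(x_1,x_2)$, with $x_i$ preperiodic for $f_i$, such that $x_1$ and $x_2$ have distinct reductions at all places not above $S$. These pairs lie on finitely many curves in $\PP^1\times\PP^1$.
\item[(b)] If $\alpha\in\PP^1(\Kbar)$ has positive canonical height for $f_1$, then only finitely many preperiodic points of $f_1$ are $S$-integral with respect to $\alpha$. If $f_1$ is not isotrivial, this applies to every non-preperiodic $\alpha$.
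\item[(c)] If an effective divisor $D$ on $A$ has a geometric component which is not special in the sense of \cite{Yamaki}, then the torsion points which are $S$-integral with respect to $D$ are not Zariski dense.
\end{itemize}
\end{cor}

For example, let $x$ and $y$ be preperiodic for $z^2+t$ and $z^3+t$ respectively. Then the pairs $(x,y)$ for which $x-y$ is an $S$-unit lie on finitely many curves.

Our results are not effective. They leave open the cases of number fields, of positive characteristic, and of general endomorphisms of $\PP^n$.

\subsection{Other work}

Our starting point is the paper of Petsche \cite{Petsche}, which proves Theorem~\ref{IhThm} for elliptic curves over function fields of any characteristic, with an explicit bound. Recently de Jong--Looper--Shokrieh \cite{dJLS} treated the prime-to-$p$ torsion of abelian varieties over function fields of curves over finite fields. Both proofs show that torsion points not on the divisor stay a fixed distance from it, so that the local height can be truncated. Petsche \cite{PetscheDyn} used the same principle for rational maps over number fields, assuming that the base point lies in the Fatou set at every place. For a general split system the principle is not available. For instance, preperiodic points accumulate at any $v$-adically repelling periodic point.

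Over number fields, Ih's conjecture is known for $\GG_m$ and elliptic curves \cite{BIR} and for Chebyshev polynomials \cite{IhTucker}, by linear forms in logarithms. Dimitrov--Habegger \cite{DH} treated essentially atoral divisors in tori. Using Roth's theorem, Szpiro--Tucker \cite{SzpiroTucker} obtained logarithmic equidistribution on $\PP^1$ for the full set of points of a given period, rather than for its Galois orbits. Chambert-Loir--Thuillier \cite{CLT} obtained it for divisors of minimal height, which in our setting means $\hhat(D)=0$.

We regard a Galois orbit as a curve in a complex family of dynamical systems, as do Gauthier--Vigny \cite{GV} and Ji--Xie \cite{JiXie}, and we rely on the equidistribution theorem of Yuan--Zhang \cite{YZ}. The use of Yomdin's theorem in Lemma~\ref{VolumeLem}(i) follows De Th\'elin--Gauthier--Vigny \cite{DGV}. The counting in Proposition~\ref{TypicalProp} is a rescaled form of Gromov's argument \cite{GromovHol}. Lemma~\ref{RigidLem} is related to the potential-theoretic characterization of polynomials by Lopes \cite{Lopes}.

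\subsection{Plan of the paper}

Let $u$ be a rational function vanishing on $D$, and let $C_m$ be the complex curve defined by $P_m$. Equidistribution locates the level set $|u|=r$ on $C_m$ for each fixed $r>0$, and the problem is to locate the zeros of $u$. We join the zeros to the level set by Brownian paths on $C_m$. As $m\to\infty$ and $r\to0$ these converge to random paths inside $D$, and it suffices to show that the limit paths are constant.

In $\S$\ref{PrelimSection} we prove that a nonconstant path ending at a typical point of $D$ is stretched by a positive proportion of the iterates of $f$. In $\S$\ref{LocalSection} we show that, for our random paths, such stretching can only be caused by an attracting cycle. A generic sequence of preperiodic curves stays away from attracting cycles at very general parameters, and this leads in $\S$\ref{GlobalSection} to Theorems \ref{LogThm} and \ref{IntThm}. Integral points are treated in $\S$\ref{SIntSection}.

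\section{Complex Preliminaries}\label{PrelimSection}

\subsection{Split families}

This section and the next are purely complex analytic. We normalize $dd^c$ so that $dd^c\log|z|$ is the Dirac mass at $0$.

Let $\Delta\Subset\Delta''\Subset\Delta'$ be concentric balls in a complex Euclidean space with coordinate $w$. A {\em split family} is a fibration
$\pi:\Xcal=\Acal\times(\PP^1)^q\to\Delta'$
together with a map $F:\Xcal\to\Xcal$ over $\Delta'$ of the following kind. The factor $\Acal\to\Delta'$ is a holomorphic family of polarized abelian varieties of dimension $n_0$, on which $F$ acts by $[2]$. On the coordinate $z_i\in\PP^1$, $F$ acts by a holomorphic family of rational maps $f_{i,w}$ of degree $d_i\geq2$. Put $d_0=4$, $n_i=1$ for $i\geq1$, and
\begin{equation*}
n=\sum_{i\geq0} n_i,\hskip1cm \delta=\prod_{i\geq0}d_i^{n_i}.
\end{equation*}
A subscript, as in $\Xcal_\Dbar$, denotes the part lying over a subset of the base.

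For $i\geq1$, let $\omega_i$ be the Fubini--Study form of mass one in the variable $z_i$. The Green current of the $i$-th factor is
\begin{equation*}
T_i=\lim_{j\to\infty}d_i^{-j}(F^j)^*\omega_i=\omega_i+dd^cg_i,
\end{equation*}
where $g_i(w,z_i)$ is continuous. Its slice over $w$ is the equilibrium measure $\mu_{i,w}$ of $f_{i,w}$. This measure is mixing, its support is the Julia set, and it is the only invariant probability measure of maximal entropy $\log d_i$ \cite{Lyubich}, \cite{Mane}. Let $T_0=\omega_0$ be the Betti form of the polarization of $\Acal$, and put $g_0=0$. This form is smooth, closed, semipositive, and positive on the fibers of $\Acal$. For all $i$ we have
\begin{equation}\label{Green}
F^*T_i=d_iT_i,\hskip1cm T_i^{n_i+1}=0.
\end{equation}

Set $T=\sum T_i$ and $p=|w|^2-\sum g_i$. Then
\begin{equation}\label{Beta}
\beta=T+dd^cp=dd^c|w|^2+\sum\omega_i
\end{equation}
is a K\"ahler form, which we use to measure distances. Write
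\begin{equation*}
\Omega_N=\sum_{j=0}^N(F^j)^*\beta,\hskip6mm B_N(x,r)=\{y\mid\dist(F^jx,F^jy)<r\text{ for }0\leq j\leq N\}.
\end{equation*}
Finally, fix a closed analytic subset $Z\subset\Xcal$ of pure dimension $n$, and define the measure $\sigma_Z=T^n\wedge[Z]$. Since $T$ has continuous local potentials, $\sigma_Z$ gives no mass to analytic subsets of dimension less than $n$.

\subsection{Two volume estimates}

We recall Yomdin's theorem (\cite{Yomdin}; see \cite{GromovYom} and \cite{Buzzi} for this form). Let $F$ be a $C^\infty$ self-map of a compact manifold, and let $\psi$ be a $C^\infty$ map of a cube into the manifold. For each $\gamma>0$ there are $r,C>0$ with the following property. For all $x$ and $N$, the set $\psi^{-1}(B_N(x,r))$ is covered by the images of at most $Ce^{\gamma N}$ self-maps $\theta$ of the cube satisfying $\|D(F^j\circ\psi\circ\theta)\|\leq1$ for $0\leq j\leq N$.

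The theorem applies to our family near $\Xcal_\Dbar$. Indeed, we may pull the family back under a smooth map from a sphere to $\Delta'$ which sends a cap diffeomorphically onto $\Delta''$.

\begin{lem}\label{VolumeLem}
{\rm (i)} For each $\gamma>0$ there are $r_0,C>0$ such that
$\sigma_Z(B_N(x,r_0))\leq Ce^{\gamma N}\delta^{-N}$ for all $x\in\Xcal_\Dbar$ and $N\geq1$.

{\rm (ii)} There is $C>0$ such that $\int_{Z_{\Delta''}}(2^N\beta+\Omega_N)^n\leq CN^n\delta^N$ for all $N\geq1$.
\end{lem}

\begin{proof}
(i) Cover the relevant compact part of a resolution of $Z$ by finitely many cubes. Yomdin's theorem, with $\gamma/2$ in place of $\gamma$, gives $r>0$ such that
\begin{equation}\label{YomdinBound}
\int_{Z\cap B_N(x,r)}\Omega_N^n\leq CN^ne^{\gamma N/2}.
\end{equation}
Put $r_0=2^{-n}r$, and let $r_0\leq\rho\leq r/2$. Choose cutoff functions $\chi_j$, equal to $1$ within distance $\rho$ of $F^jx$ and supported within distance $2\rho$, with uniformly bounded $C^2$ norms. By the Cauchy--Schwarz inequality, the product $\chi=\prod_{j=0}^N\chi_j\circ F^j$ satisfies $\pm dd^c\chi\leq CN\Omega_N$. By $(\ref{Green})$ we have $d_i^NT_i=(F^N)^*\omega_i+dd^c(g_i\circ F^N)$. Integrating by parts against $\chi$ gives
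\begin{equation*}
d_i^N\int_{B_N(x,\rho)}T_i\wedge\Xi\leq CN\int_{B_N(x,2\rho)}\Omega_N\wedge\Xi
\end{equation*}
for every closed positive current $\Xi$ of bidimension $(1,1)$. Now $T^n$ is a constant multiple of $\bigwedge T_i^{n_i}$. Apply the last inequality once to each of these $n$ factors, and then use $(\ref{YomdinBound})$.

(ii) We have $(F^j)^*\beta=\sum d_i^jT_i+dd^c(p\circ F^j)$, and the functions $p\circ F^j$ are uniformly bounded over compact subsets of $\Delta'$. Hence, if $\chi$ is a cutoff function of $w$ and $j\leq N$,
\begin{equation*}
\int\chi\,(F^j)^*\beta\wedge\Xi\leq\int_{\mathrm{supp}\,\chi}\Big(\sum d_i^NT_i+C\beta\Big)\wedge\Xi.
\end{equation*}
Using nested cutoffs, we bound $\int_{Z_{\Delta''}}\beta^l\wedge\Omega_N^{n-l}$ by $CN^{n}$ times the integral of $\beta^l\wedge(\sum d_i^NT_i+\beta)^{n-l}$ over a fixed compact subset of $Z$. A nonzero monomial in the expansion contains each $T_i$ at most $n_i$ times, and it contains at most $n-l$ such factors in all. Its coefficient is therefore $O(\delta^N2^{-Nl})$. Multiply by $2^{Nl}$ and sum over $l$.
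\end{proof}

\subsection{Typical points}

By a continuum we mean a compact connected set with more than one point.

\begin{prop}\label{TypicalProp}
There are $\epsilon,\kappa>0$ such that $\sigma_Z$-almost every $x\in Z_\Dbar$ has the following two properties.
\begin{itemize}
\item[(a)] For $1\leq i\leq q$, the $z_i$-coordinates of the points $F^jx$ equidistribute with respect to $\mu_{i,\pi(x)}$.
\item[(b)] Let $\Gamma\subset Z_\Dbar$ be a continuum containing $x$. For all large $N$, we have $\diam F^j(\Gamma)>\epsilon$ for more than $\kappa N$ of the indices $0\leq j\leq N$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Fix $h<h'<\log\delta$. Consider the points of $\Xcal_\Dbar$ whose empirical measures have a limit point of entropy at most $h$. By \cite{Bowen} Thm. 2, this set has topological entropy at most $h$ in Bowen's sense. For any $r_0>0$ it can thus be covered by balls $B_{N_a}(x_a,r_0)$ with $\sum_a e^{-h'N_a}$ arbitrarily small. By Lemma~\ref{VolumeLem}(i) it is $\sigma_Z$-null.

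So for almost every $x$, every limit of the empirical measures has entropy at least $\log\delta$. Such a limit lives on the fiber over $\pi(x)$. Its entropy is at most the sum of the entropies of its marginals, and the $i$-th marginal has entropy at most $n_i\log d_i$. Each marginal therefore has maximal entropy, which proves (a).

(b) Take $\gamma=1/10$ in Lemma~\ref{VolumeLem}(i), and choose a small $\epsilon<\min(1,r_0/6)$. Partition $\Xcal_\Dbar$ into $Q$ sets of diameter less than $\epsilon$. Let $E_N$ be the compact set of points $x$ which lie on a continuum $\Gamma_x\subset Z_\Dbar$ such that $\diam\Gamma_x\geq1/N$, and such that $\diam F^j(\Gamma_x)\leq\epsilon$ for all $0\leq j\leq N$ outside some set $J$ with $|J|\leq\kappa N$. By the Borel--Cantelli lemma it suffices to show that $\sum\sigma_Z(E_N)<\infty$ when $\kappa$ is small.

Fix $J$, and let $E_{N,J}$ be the corresponding part of $E_N$. Choose a maximal subset $\{x_1,\dots,x_M\}$ of $E_{N,J}$ such that for $a\neq b$ there is an index $j\notin J$ with $\dist(F^jx_a,F^jx_b)\geq3\epsilon$. By connectedness, each $\Gamma_{x_a}$ contains at least $2^{N/2}/N$ points whose mutual distances are at least $\epsilon2^{-N/2}$.

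Embed $Z$ in $\Xcal^{N+2}$ by $y\mapsto(y,y,Fy,\dots,F^Ny)$. Use the metric $2^N\beta$ on the first factor and $\beta$ on the others. The points just chosen, at least $M2^{N/2}/N$ in number, now have mutual distances at least $\epsilon$. Points on the same continuum are separated in the first factor, and points on different continua are separated at an index $j\notin J$.

By Lelong's inequality, the ball of radius $\epsilon/2$ about each of these points meets the image of $Z$ in a set of volume at least $c>0$. The constant $c$ does not depend on $N$. Indeed, for small $\epsilon$ the ball lies in a product of charts which is $2$-bi-Lipschitz to a Euclidean domain, and Lelong's constant does not depend on the ambient dimension. Lemma~\ref{VolumeLem}(ii) now gives
\begin{equation*}
M\leq CN^{n+1}2^{-N/2}\delta^N.
\end{equation*}

By maximality, each point of $E_{N,J}$ stays within $3\epsilon$ of some $x_a$ at all times $j\notin J$. Using the partition at the times $j\in J$, we cover $E_{N,J}$ by at most $MQ^{\kappa N}$ balls $B_N(\cdot,r_0)$. For small $\kappa$, the number of sets $J$ multiplied by $Q^{\kappa N}$ is $O(e^{N/10})$. Thus $\sigma_Z(E_N)\leq CN^{n+1}e^{N/5}2^{-N/2}$, which is summable.
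\end{proof}

\subsection{A rigidity property of the equilibrium measure}

Write $[z,a]$ for the chordal distance on $\PP^1(\CC)$, so that $dd^c\log[\cdot,a]=\delta_a-\omega$, where $\omega$ is the Fubini--Study form.

\begin{lem}\label{RigidLem}
Let $f\in\CC(z)$ have degree at least $2$ and equilibrium measure $\mu=\omega+dd^cg$. Let $\eta$ be an $f$-invariant probability measure giving no mass to attracting (or superattracting) cycles. Suppose that
\begin{equation}\label{Domination}
U(a):=\int\big(\log[z,a]-g(z)\big)\,d(\mu-\eta)(z)\geq0\hskip5mm\text{for all }a\in\PP^1(\CC).
\end{equation}
Then $\eta=\mu$.
\end{lem}

\begin{proof}
We have $dd^cU=\mu-\eta$. Since $\mu$ has a continuous potential, $U$ is lower semicontinuous. The function $\int\log[z,a]\,d\mu(a)-g(z)$ is constant, so $\int U\,d\mu=0$. The open set $\{U>0\}$ is thus $\mu$-null, and $U$ vanishes on the Julia set.

We claim that $\eta$ is carried by the Julia set. If not, Poincar\'e recurrence and the classification of periodic Fatou components give a Siegel disc or Herman ring $V$, and a compact set $V_0\subset V$, with $\eta(V_0)>0$. The domain $V$ is regular for the Dirichlet problem. Let $\varpi_a$ be its harmonic measure at $a\in V$. Let $U_0$ be the Green potential of $\eta|_{V_0}$ in $V$, extended by zero. Then
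\begin{equation*}
dd^cU_0=\hat\eta-\eta|_{V_0},\hskip1cm\hat\eta=\int_{V_0}\varpi_a\,d\eta(a).
\end{equation*}
The Riesz decomposition in $V$ shows that $U-U_0\geq0$, and this difference vanishes on $\partial V$. By Grishin's lemma (\cite{Sodin} Cor. 1), the Riesz charge of a nonnegative difference of subharmonic functions is nonnegative on its zero set. It follows that $\hat\eta\leq\mu$. By Harnack's inequality, every $\varpi_a$ is then absolutely continuous with respect to $\mu$.

Let $\ell$ be the period of $V$, let $\psi$ be continuous on $\PP^1(\CC)$, and let $\tilde\psi$ be the harmonic extension of $\psi|_{\partial V}$ to $V$. The harmonic extension of $\psi\circ f^{\ell j}$ is $\tilde\psi\circ f^{\ell j}$. Since $\mu$ is mixing,
\begin{equation*}
\tilde\psi(f^{\ell j}(a))=\int\psi\circ f^{\ell j}\,d\varpi_a\longrightarrow\int\psi\,d\mu.
\end{equation*}
Every $a\in V$ is recurrent, so $\tilde\psi$ is constant. Thus every continuous function is constant on $\partial V$, which is absurd. This proves the claim.

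Now $U=0$ on the support of $\eta$. Hence $\eta$ has finite logarithmic energy, and $\iint\log[z,a]\,d(\mu-\eta)\,d(\mu-\eta)=\int U\,d(\mu-\eta)=0$. The energy form is definite on differences of probability measures of finite energy, so $\eta=\mu$.
\end{proof}

The hypothesis on attracting cycles is needed: if $f$ is a polynomial, then $\eta=\delta_\infty$ satisfies $(\ref{Domination})$.

\section{The Main Local Theorem}\label{LocalSection}

\subsection{Admissible random paths}

We keep the notation of $\S$\ref{PrelimSection}. Let $\Pcal$ be the cone of continuous functions $\varphi$, defined near $\Xcal_\Dbar$, such that $dd^c\varphi+aT\geq0$ for some $a\geq0$. It contains $p$ and is stable under $\varphi\mapsto\varphi\circ F$. Its elements are subharmonic on any holomorphic curve on which $T$ vanishes.

We consider continuous paths $Y:[0,\infty]\to\Xcal_\Dbar$, $s\mapsto Y_s$, with the uniform topology. A finite measure $\Wsf$ on this path space is {\em admissible} if $\varphi(Y_s)$ is a submartingale under $\Wsf$ for every $\varphi\in\Pcal$. This condition can be tested against bounded continuous functions of the past, so it is preserved by sums and by weak limits. We write $\EE$ for the integral with respect to $\Wsf$.

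\subsection{Admissible paths ending at typical points}

\begin{thm}\label{LocalThm}
Let $\Kcal\subset\Xcal_\Dbar$ be compact, with $F(\Kcal)\subset\Kcal$. Let $G\subset Z_\Dbar$ be a Borel set whose points $x$ satisfy {\rm (a)} and {\rm (b)} of Proposition~\ref{TypicalProp}, and also
\begin{itemize}
\item[(c)] no point of $\Kcal$ lying over $\pi(x)$ has a coordinate $z_i$ which is an attracting periodic point of $f_{i,\pi(x)}$.
\end{itemize}
Let $\Wsf$ be an admissible measure carried by paths in $Z\cap\Kcal$. Then $\Wsf$-almost every path with $Y_\infty\in G$ is constant.
\end{thm}

\begin{proof}
Suppose not. A finite measure on a Euclidean space is carried, up to arbitrarily small mass, by a product of Cantor sets. So there is a totally disconnected compact set $G'\subset G$ such that the nonconstant paths ending in $G'$ have positive measure. Such a path cannot lie in $G'$. Hence there is a time $s_0$ for which the event
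$E=\{Y_{s_0}\notin G',\ Y_\infty\in G'\}$
has positive measure. With $\inf\emptyset=\infty$, define the stopping times
\begin{equation*}
\tau=\inf\{s\geq s_0\mid Y_s\in G'\},\hskip6mm\tau_l=\inf\{s\geq s_0\mid\dist(Y_s,G')\leq1/l\},
\end{equation*}
and let $H=\{Y_\tau\in G'\}\supset E$. The $\tau_l$ increase to $\tau$. For a path not in $H$ we have $\tau_l=\tau=\infty$ when $l$ is large. Put
\begin{equation*}
e_{l,N}=\frac{1}{N+1}\sum_{j=0}^N\EE\big[p(F^jY_\tau)-p(F^jY_{\tau_l})\big].
\end{equation*}
We will bound this quantity from below, and then show that it tends to zero along a subsequence.

{\em Step 1: the lower bound.} Fix a smooth embedding $\iota$ of $\Xcal$ in a Euclidean space. By $(\ref{Beta})$ there is $a>0$ such that $ap-|\iota-\iota(y)|^2\in\Pcal$ for all $y\in\Xcal_\Dbar$. Let $\theta$ be the first time after $\tau_l$ at which $F^jY$ is at distance $\epsilon/2$ from $F^jY_{\tau_l}$, or $\theta=\tau$ if that is earlier. Optional stopping, conditionally on the path up to $\tau_l$, gives
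\begin{equation*}
\begin{split}
\EE\,|\iota(F^jY_\theta)-\iota(F^jY_{\tau_l})|^2&\leq a\,\EE\big[p(F^jY_\theta)-p(F^jY_{\tau_l})\big]\\
&\leq a\,\EE\big[p(F^jY_\tau)-p(F^jY_{\tau_l})\big].
\end{split}
\end{equation*}
Writing $\Gamma_l=Y([\tau_l,\tau])$, we deduce that
\begin{equation*}
\Wsf\big(\diam F^j(\Gamma_l)>\epsilon\big)\leq C\,\EE\big[p(F^jY_\tau)-p(F^jY_{\tau_l})\big],
\end{equation*}
with $C$ independent of $j$ and $l$. On $E$ we have $Y_{\tau_l}\notin G'$, so $\Gamma_l$ is a continuum in $Z_\Dbar$ containing the point $Y_\tau\in G$. Property (b) and Fatou's lemma give
\begin{equation}\label{Lower}
\liminf_{N\to\infty}e_{l,N}\geq\kappa\,\Wsf(E)/C>0\hskip5mm\text{for every }l.
\end{equation}

{\em Step 2: an invariant measure.} For each $l$, average over $0\leq j\leq N$ the distributions of $F^jY_{\tau_l}$ under $\Wsf|_H$, and take a weak limit along a subsequence of $N$. Then take a weak limit $\eta$ along a subsequence of $l$. All limits below are along these subsequences.

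The measure $\eta$ is $F$-invariant and carried by $\Kcal$. Its projection $\vartheta$ to the base is the distribution of $\pi(Y_\tau)$ under $\Wsf|_H$, which is carried by $\pi(G')$. Disintegrate $\eta$ over $\vartheta$, and let $\eta_{i,w}$ be the $z_i$-marginal of the fiber measure. For $\vartheta$-almost every $w$ this is an $f_{i,w}$-invariant probability measure, and by (c) it gives no mass to attracting cycles.

Let $\chi(w)$ and $\psi(w,z_i)$ be continuous. We claim that
\begin{equation}\label{Limit}
\begin{split}
\lim_l\lim_N\frac1{N+1}\sum_{j=0}^N\EE\Big[\chi(\pi Y_{\tau_l})&\big(\psi(F^jY_\tau)-\psi(F^jY_{\tau_l})\big)\Big]\\
&=\int\chi(w)\int\psi(w,\cdot)\,d(\mu_{i,w}-\eta_{i,w})\,d\vartheta(w).
\end{split}
\end{equation}
The paths outside $H$ contribute $o(1)$ as $l\to\infty$, uniformly in $j$. On $H$, the terms involving $\psi(F^jY_{\tau_l})$ converge by the definition of $\eta$. In the terms involving $\psi(F^jY_\tau)$ we may replace $\chi(\pi Y_{\tau_l})$ by $\chi(\pi Y_\tau)$, again with a uniformly small error. These terms then converge by property (a) and dominated convergence. This proves $(\ref{Limit})$.

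{\em Step 3: the contradiction.} For $a\in\PP^1(\CC)$ and $R>0$, the function
\begin{equation*}
\psi(w,z_i)=\max(\log[z_i,a],-R)-g_i(w,z_i)
\end{equation*}
satisfies $dd^c\psi+T_i\geq0$, so it belongs to $\Pcal$. For this $\psi$ and any $\chi\geq0$, the left-hand side of $(\ref{Limit})$ is nonnegative by optional stopping. Thus $\int\psi(w,\cdot)\,d(\mu_{i,w}-\eta_{i,w})\geq0$ for $\vartheta$-almost every $w$. By continuity in $(a,R)$, one null set serves for all $a$ and $R$.

Letting $R\to\infty$ we obtain $(\ref{Domination})$, and Lemma~\ref{RigidLem} shows that $\eta_{i,w}=\mu_{i,w}$ for $\vartheta$-almost every $w$. Hence $(\ref{Limit})$ vanishes for $\chi=1$ and $\psi=g_i$. We also have $\EE[|\pi Y_\tau|^2-|\pi Y_{\tau_l}|^2]\to0$. Since $p=|w|^2-\sum_{i\geq1} g_i$, it follows that $\lim_l\lim_Ne_{l,N}=0$. This contradicts $(\ref{Lower})$.
\end{proof}

\section{The Global Equidistribution Theorem}\label{GlobalSection}

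\subsection{Overview}

We return to a split system over $K$ and a generic sequence $(P_m)$ of preperiodic points. The metrized bundle $\Lbar$ is nef, $\Lbar^{n+1}=0$, and each $P_m$ has height zero. Let $\Hbar$ be $\mathcal O(1)$ on $\PP^1$ with its standard metrics, and let $h$ be the associated Weil height on $\Kbar$. We will use the following known results.
\begin{itemize}
\item[(A)] (\cite{Faber}, \cite{Gubler}) The orbits $O(P_m)$ equidistribute with respect to $\mu_v$ against continuous functions. Moreover, let $\Mbar$ be an ample line bundle with a semipositive adelic metric on an $n$-dimensional projective variety over $K$. Along any generic sequence, the lower limit of the heights is at least $\Mbar^{n+1}/((n+1)M^n)$.
\item[(B)] (\cite{CLT}) Local heights are $\mu_v$-integrable. For a nonzero section $s$ of a power of $L$ we have $\hhat(\dv s)=\sum_v\int\log\|s\|_v\,d\mu_v$.
\item[(C)] (\cite{YZ}, Chapters 5 and 6) A polarized dynamical system over a quasi-projective variety over a number field carries a nef invariant adelic line bundle, whose curvature at a complex place is the Green current. Let $\Mbar$ be a nef adelic line bundle on a quasi-projective variety $V$ over a number field. Suppose that $c_1(\Mbar)^{\dim V}\neq0$ on $V(\CC)$. Then the Galois orbits of any generic sequence of points of height zero equidistribute with respect to the normalization of this measure. (Such a sequence is small, by nefness and the fundamental inequality.)
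\item[(D)] (\cite{Guo}; see also \cite{GV}) For nef adelic line bundles $\Mbar_i$ on $V$, the total mass of $c_1(\Mbar_1)\wedge\dots\wedge c_1(\Mbar_{\dim V})$ on $V(\CC)$ is the intersection number of their geometric parts.
\end{itemize}

\subsection{Spreading out}

Fix nonzero sections $s,s'$ of a positive power of $L$ whose divisors have no common component, and put $u=s/s'$. We may assume that no $P_m$ lies on either divisor. Choose a finitely generated field $k_1\subset k$ over which $B$, $X$, $f$, $L$, $s$, $s'$ and the components of $\dv s$ are defined, and let $K_1=k_1(B)$. Preperiodic points are algebraic over $K_1$. Let $k_0$ be the algebraic closure of $\QQ$ in $k_1$, and fix an embedding $k_0\subset\CC$. Choose a transcendence basis $c=(c_1,\dots,c_e)$ of $k_1$ and an element $t\in K_1\setminus k_1$. Put
\begin{equation*}
b=[k_1:k_0(c)],\hskip1cm b_m=[K_1(P_m):K_1].
\end{equation*}
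When $k=\bar\QQ$ we have $e=0$ and $b=1$, and the averages over $\TT$ below can be ignored.

Let $\Lambda$ be a smooth affine variety over $k_0$ with function field $K_1$. After shrinking $\Lambda$ we may assume that $w=(c,t):\Lambda\to\GG_m^e\times\mathbb A^1$ is \'etale. We may also assume that our data extend to a family $\pi:\Xcal\to\Lambda$, with endomorphism $F$, in which $\dv s$ and $\dv s'$ are flat over $\Lambda$. The generic fiber of $c:\Lambda\to\GG_m^e$ is a curve $B\setminus S$ over $k_1$. By shrinking $\Lambda$ further, we can make $S$ contain any given finite set of places. Over small balls in $\Lambda(\CC)$, with coordinate $w$, we obtain split families.

Let $\TT\subset(\CC^\times)^e$ be the unit torus, with Haar probability measure $d\xi$, and put
\begin{equation*}
\Theta=\bigwedge_{l=1}^e dd^c\log^+|c_l|=\int_\TT[c=\xi]\,d\xi.
\end{equation*}
Almost every $\xi\in\TT$ has algebraically independent coordinates. The fiber of $\Lambda(\CC)$ over such a point is the disjoint union of the $b$ complex curves obtained from $B\setminus S$ through the $k_0$-embeddings $k_1\to\CC$ sending $c$ to $\xi$.

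Let $\Ccal_m$ be the closure of $P_m$ in $\Xcal$. It is finite of degree $b_m$ over $\Lambda$, and each proper closed subvariety of $\Xcal$ contains only finitely many of the $\Ccal_m$. Let $C_{m,\xi}$ be the normalization of the fiber of $\Ccal_m$ over $\xi$, and let $\bar C_{m,\xi}$ be its smooth compactification. A relation $F^j=F^{j'}$ with $j\neq j'$ holds on $\Ccal_m$, so $(\ref{Green})$ gives
\begin{equation}\label{Null}
T=0\hskip5mm\text{on }C_{m,\xi}.
\end{equation}

We will compare the following two measures on $\Xcal(\CC)$:
\begin{equation*}
\nu_m=\frac1{b_m}\int_\TT\big[\dv(s|_{C_{m,\xi}})\big]\,d\xi,\hskip1cm\sigma=\frac1{L^n}\,T^n\wedge\Theta\wedge[\dv s].
\end{equation*}
A component $D$ of $\dv s$ of multiplicity $a$ contributes mass $ab\,I_S(P_m,D)$ to $\nu_m$. It contributes mass $ab\,\hhat(D)$ to $\sigma$. This follows from (D), because intersecting with $c_1^*H,\dots,c_e^*H$ amounts to restricting to the generic fiber of $c$.

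\begin{prop}\label{MainProp}
For every continuous, compactly supported $\phi\geq0$ on $\Xcal(\CC)$,
\begin{equation*}
\liminf_{m\to\infty}\int\phi\,d\nu_m\geq\int\phi\,d\sigma.
\end{equation*}
\end{prop}

The proof occupies the next three subsections. We may assume that $\sigma\neq0$.

\subsection{The level sets of $u$}

Let $\Xcal^\circ$ be the open set where $ss'\neq0$. For rational $0<r<1$, define measures on $\Xcal^\circ(\CC)$ by
\begin{equation*}
\nu_{m,r}=\frac1{b_m}\int_\TT dd^c\log^+|u/r|\big|_{C_{m,\xi}}\,d\xi,\hskip6mm\sigma_r=\frac1{L^n}\,T^n\wedge\Theta\wedge dd^c\log^+|u/r|.
\end{equation*}
The currents $T$ and $dd^c\log^+|c_l|$ have continuous potentials, so $\sigma_r\to\sigma$ on $\{s'\neq0\}$ as $r\to0$. This open set carries $\sigma$. In particular $\sigma_r\neq0$ for small $r$. By (D), the mass of $\sigma_r$ is $bh_0$, where $h_0=(\Lbar^n\cdot\Hbar)/L^n$ is computed on the closure in $X\times\PP^1$ of the graph of $u$. Thus $h_0>0$.

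\begin{lem}\label{LevelLem}
We have $\liminf h(u(P_m))\geq h_0$. For each fixed $r$ and each continuous, compactly supported $\phi\geq0$ on $\Xcal(\CC)$,
\begin{equation*}
\liminf_{m\to\infty}\int\phi\,d\nu_{m,r}\geq\int\phi\,d\sigma_r.
\end{equation*}
\end{lem}

\begin{proof}
Apply (A) to $\Lbar+\rho\Hbar$ on the graph of $u$, for rational $\rho>0$. Both bundles are nef, so
\begin{equation*}
\rho\liminf h(u(P_m))\geq\frac{(\Lbar+\rho\Hbar)^{n+1}}{(n+1)(L+\rho H)^n}\geq\frac{\rho\,(\Lbar^n\cdot\Hbar)}{(L+\rho H)^n}.
\end{equation*}
Dividing by $\rho$ and letting $\rho\to0$ proves the first assertion.

For the second we may assume, by monotone convergence, that $\phi$ has compact support in $\Xcal^\circ(\CC)$. Consider $\Psi=(c,u/r):\Xcal^\circ\to\GG_m^{e+1}$. Let $\Mbar$ be the nef adelic line bundle on $\Xcal^\circ/k_0$ obtained by adding the invariant bundles of the factors of $\Xcal$ to the pullbacks of $\Hbar$ under the $e+1$ coordinates of $\Psi$. By $(\ref{Green})$, the measure $c_1(\Mbar)^{n+e+1}$ is a positive multiple of $\sigma_r$.

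Fix $\rho>0$. By (C), there is a proper closed subvariety $W$ of $\Xcal^\circ$ with the following property: the Galois average of $\phi$ at any point of $\Mbar$-height zero outside $W$ is within $\rho$ of $(bh_0)^{-1}\int\phi\,d\sigma_r$.

For large $m$ we have $\Ccal_m\not\subset W$, and $\Psi$ is generically finite on $\Ccal_m$, of degree $bb_mh(u(P_m))$. Let $\Sigma_N$ be the set of points of $\Ccal_m\setminus W$ lying above those $N$-torsion points of $\GG_m^{e+1}$ over which this map is finite and \'etale. The set $\Sigma_N$ is Galois stable, and its points have $\Mbar$-height zero. As $N\to\infty$, the $N$-torsion points equidistribute in the unit torus, and the proportion of them on any proper subvariety tends to zero. So $\Sigma_N$ equidistributes with respect to $\nu_{m,r}/(bh(u(P_m)))$. It follows that
\begin{equation*}
\bigg|\frac{1}{bh(u(P_m))}\int\phi\,d\nu_{m,r}-\frac1{bh_0}\int\phi\,d\sigma_r\bigg|\leq\rho.
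\end{equation*}
Together with the first assertion, this proves the second.
\end{proof}

We also need an estimate of Liouville type.

\begin{lem}\label{LiouvilleLem}
The heights $h(u(P_m))$ are bounded. For each relatively compact $\Delta\subset\Lambda(\CC)$, so are the numbers
\begin{equation*}
\frac1{b_m}\int_\TT\int_{(C_{m,\xi})_\Delta}\log^+|1/u|\;dd^c|t|^2\,d\xi.
\end{equation*}
\end{lem}

\begin{proof}
The first assertion follows from the functoriality of heights. For the second we use an arithmetic height in the sense of Moriwaki \cite{Moriwaki}; see \cite{ChenMoriwaki} for the general framework.

Let $\varrho$ be the product of $d\xi$ with the Fubini--Study measure in $t$. For a primitive polynomial $Q\in\ZZ[c,t]$, the number $\mathsf m(Q)=\int\log|Q|\,d\varrho$ is at least the logarithmic Mahler measure of $Q$, and so it is nonnegative. Give $\QQ(c,t)$ the following absolute values: the archimedean ones obtained by evaluation, weighted by $\varrho$; the Gauss norms at the rational primes; and $e^{-\ord_Q}$ with weight $\mathsf m(Q)$, for $Q$ primitive and irreducible, taken up to sign. They satisfy the product formula, and so they define Weil heights over the algebraic closure of $\QQ(c,t)$.

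These heights are functorial up to bounded terms, since $\log|a|$ is integrable for each fixed $a\neq0$. In each factor of $X$, preperiodic points therefore have bounded height. Hence so do the numbers $1/u(P_m)$. All local terms of this height are nonnegative, and a constant multiple of its archimedean part bounds the integral in the statement.
\end{proof}

\subsection{Avoiding attracting cycles}

Let $\Ucal$ be the set of points of $\Xcal(\CC)$ having a neighborhood whose preperiodic points all lie in a proper closed $k_0$-subvariety of $\Xcal$. This set is open, and $F^{-1}(\Ucal)\subset\Ucal$. Call $w\in\Lambda(\CC)$ {\em very general} if it lies on no proper closed $k_0$-subvariety of $\Lambda$. Every component of $\dv s$ dominates $\Lambda$, so $\sigma$-almost every point lies over a very general parameter.

\begin{lem}\label{TrapLem}
Every point of $\Ucal$ has a neighborhood which meets only finitely many of the $\Ccal_m$. If $x$ lies over a very general $w$, and its coordinate $z_i$ is an attracting periodic point of $f_{i,w}$, then $x\in\Ucal$.
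\end{lem}

\begin{proof}
Suppose that the preperiodic points of an open set lie in the proper $k_0$-subvariety $W$. If this set meets $\Ccal_m(\CC)$, then a nonempty open subset of $\Ccal_m(\CC)$ lies in $W$. Hence $\Ccal_m\subset W$, which happens for only finitely many $m$.

Let $\ell$ be the period of the attracting point. It persists as a holomorphic function $a(w')$ near $w$, algebraic over $K_1$. Any Taylor coefficient of $f_{i,w'}^\ell$ at $a(w')$ which vanishes at the very general point $w$ vanishes identically. So near $(w,a(w))$ we have
\begin{equation*}
f_{i,w'}^\ell(z)-a(w')=(z-a(w'))^{j}R(w',z),
\end{equation*}
with $j\geq1$ and $R$ nowhere zero. On a small disc about $a(w')$, of radius independent of $w'$, the map $f_{i,w'}^\ell$ is thus a contraction which sends no point other than $a(w')$ to $a(w')$. Its only preperiodic point in this disc is $a(w')$. All preperiodic points of $F$ near $x$ therefore lie on the hypersurface $f_i^\ell(z_i)=z_i$.
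\end{proof}

\subsection{Brownian motion on preperiodic curves}

\begin{proof}[Proof of Proposition~\ref{MainProp}]
Using a partition of unity, we may assume that $\phi$ is supported over a ball $\Delta_1$, where $\Delta_1\Subset\Delta\Subset\Delta'$ are concentric coordinate balls. Pass to a subsequence along which $\int\phi\,d\nu_m$ tends to its lower limit. By Lemma~\ref{LevelLem}, we may assume that $u$ is nonconstant on every component of $\bar C_{m,\xi}$. By the same lemma and a diagonal argument, there are rational numbers $r_m\to0$ such that
\begin{equation}\label{Slow}
\liminf_{m\to\infty}\int\psi\,d\nu_{m,r_m}\geq\int\psi\,d\sigma
\end{equation}
for every continuous, compactly supported $\psi\geq0$.

{\em Step 1: the paths.} On $\bar C_{m,\xi}$, start Brownian motion from the zeros of $u$, each weighted by its multiplicity, and stop it when $|u|=r_m$. The function $\log^+|r_m/u|$ is the Green potential of the starting measure in the domain $\{|u|<r_m\}$. So the distribution of the final point is $dd^c\log^+|u/r_m|$.

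From each path we extract successive {\em excursions}. An excursion begins at the first time the path is over $\bar\Delta_1$, counting from time zero or from the end of the preceding excursion. It ends when the path reaches $\pi^{-1}(\partial\Delta)$ or is stopped. Parametrize each excursion from time zero as Brownian motion for the metric induced by $\beta$, and keep it constant after it ends. Sum the distributions of the first, second, and later excursions, divide by $b_m$, and integrate over $\xi\in\TT$. This defines a measure $\Wsf_m$ on paths in $\Xcal_\Dbar$.

An excursion which begins over the open ball $\Delta_1$ begins at a zero of $u$. A path which is stopped over $\Delta_1$ is stopped during an excursion. Hence, for $\psi\geq0$ supported over $\Delta_1$,
\begin{equation}\label{Ends}
\int\psi(Y_0)\,d\Wsf_m\leq\int\psi\,d\nu_m,\hskip1cm\int\psi(Y_\infty)\,d\Wsf_m=\int\psi\,d\nu_{m,r_m}.
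\end{equation}

{\em Step 2: compactness.} Each path has at most one excursion which does not end over $\partial\Delta$. These contribute at most $bh(u(P_m))$ to the mass of $\Wsf_m$. The coordinates $c$ are constant along a path, so during any other excursion $t$ changes by at least $\rho=\dist(\bar\Delta_1,\partial\Delta)$. Since $t$ is holomorphic, it is a martingale along each excursion. By optional stopping and the occupation formula, the expected number of such excursions on $\bar C_{m,\xi}$ is at most
\begin{equation*}
\rho^{-2}\int_{(C_{m,\xi})_\Delta}\log^+|r_m/u|\;dd^c|t|^2.
\end{equation*}
Lemma~\ref{LiouvilleLem} now shows that the masses of the $\Wsf_m$ are bounded.

Let $\psi$ be smooth on $\Xcal$. On any holomorphic curve in $\Xcal_\Dbar$, with the induced metric, the gradient and the Laplacian of $\psi$ are bounded by a fixed multiple of $\|\psi\|_{C^2}$. Apply It\^o's formula to the coordinates of a smooth embedding of $\Xcal$. This gives
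\begin{equation*}
\int\dist(Y_{s_1},Y_{s_2})^4\,d\Wsf_m\leq C|s_1-s_2|^2\hskip5mm\text{for }|s_1-s_2|\leq1,
\end{equation*}
with $C$ independent of $m$. Moreover, $(\ref{Beta})$ and $(\ref{Null})$ give $dd^cp=\beta$ on $C_{m,\xi}$. The bounded function $p$ thus has constant positive Laplacian on the curve, so the expected duration of an excursion is uniformly bounded. By Kolmogorov's criterion the $\Wsf_m$ are tight on the space of continuous paths on $[0,\infty]$. Pass to a subsequence converging weakly to $\Wsf$.

{\em Step 3: the limit paths.} We have $|u|\leq r_m$ along the paths of $\Wsf_m$, so $\Wsf$ is carried by paths in $\{s=0\}$. By Lemma~\ref{TrapLem}, it is carried by paths which avoid $\Ucal$.

Form the split family $\Xcal_{\Delta'}\times(\PP^1)^e$, with the map $z\mapsto z^2$ on each new factor. Embed $\Xcal_{\Delta'}$ in it by $x\mapsto(x,c(\pi x))$. The image $Z$ of $\{s=0\}$ has pure dimension $n+e$, which is the relative dimension of the new family. The measures $\sigma_Z$ and $\sigma$ have the same null sets. The compact set $\Kcal=(\Xcal_\Dbar\setminus\Ucal)\times\TT$ is forward invariant, and $\Wsf$ is carried by paths in $Z\cap\Kcal$.

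The Green current of the new family vanishes on $C_{m,\xi}$, by $(\ref{Null})$ and because $c$ is constant there. The functions of the cone $\Pcal$ are therefore subharmonic on these curves. So each $\Wsf_m$ is admissible, and hence so is $\Wsf$.

By Proposition~\ref{TypicalProp} and Lemma~\ref{TrapLem}, there is a Borel set $G\subset Z_\Dbar$ of full $\sigma$-measure whose points satisfy (a), (b) and (c). Theorem~\ref{LocalThm} shows that $Y_0=Y_\infty$ for almost every path with $Y_\infty\in G$. By $(\ref{Slow})$ and $(\ref{Ends})$, the distribution of $Y_\infty$ under $\Wsf$ dominates $\sigma$ over $\Delta_1$. We conclude that
\begin{equation*}
\lim_{m\to\infty}\int\phi\,d\nu_m\geq\int\phi(Y_0)\,d\Wsf\geq\int_{\{Y_\infty\in G\}}\phi(Y_\infty)\,d\Wsf\geq\int\phi\,d\sigma.\qedhere
\end{equation*}
\end{proof}

\subsection{The proofs of Theorems \ref{LogThm} and \ref{IntThm}}

We first show that
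\begin{equation}\label{LowerI}
\liminf_{m\to\infty}I_S(P_m,D)\geq\hhat(D)
\end{equation}
for every effective divisor $D$ and every $S$ for which $I_S$ is defined. By additivity we may assume that $D$ is irreducible. Enlarging $S$ can only decrease $I_S$, and any two models agree outside finitely many places. So we may use the model and the set $S$ constructed above, with a section $s$ vanishing on $D$. In Proposition~\ref{MainProp}, let $\phi$ increase to the characteristic function of the complement of the other components of $\dv s$. The measure $\sigma$ gives no mass to the intersection of two components. Hence $(\ref{LowerI})$ follows from the computation of masses preceding that proposition.

Now let $D$ be any effective divisor, and choose $s$ with $\dv s=D+D'$ and $D'$ effective. Take $S$ so large that outside $S$ the model is smooth, the canonical metric is the model metric, and the divisor of $s$ on the model has no vertical component. Write $\langle\cdot\rangle_m$ for the average over $O(P_m)$. Since $P_m$ has height zero,
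\begin{equation}\label{Product}
I_S(P_m,D)+I_S(P_m,D')=\sum_{v\in S}\langle\log\|s\|_v\rangle_m.
\end{equation}
By (A) and truncation, for each $v$ we have
\begin{equation}\label{Upper}
\limsup_{m\to\infty}\langle\log\|s\|_v\rangle_m\leq\int\log\|s\|_v\,d\mu_v.
\end{equation}
The integrals vanish for $v\notin S$, so by (B) their sum over $v\in S$ is $\hhat(D)+\hhat(D')$. Apply $(\ref{LowerI})$ to both terms on the left of $(\ref{Product})$, and $(\ref{Upper})$ to each term on the right. The lower and upper bounds have the same sum, so every term converges to its bound. This proves Theorem~\ref{IntThm}.

It also shows that $\langle\log\|s\|_v\rangle_m\to\int\log\|s\|_v\,d\mu_v$ at every place $v$, since we may assume $v\in S$. Write $-\log\|s\|_v=\lambda_{D,v}+\lambda_{D',v}$, where $\lambda_{D',v}$ is a local height for $D'$. By (A) and truncation, the lower limit of the average of each summand is at least its integral. The average of the sum converges to the integral of the sum, so the same is true of each summand. This proves Theorem~\ref{LogThm}. \qed

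\section{The Non-density of $S$-integral Preperiodic Points}\label{SIntSection}

\begin{proof}[Proof of Theorem~\ref{IhThm}]
Enlarging $S$ preserves $S$-integrality, so we may assume that Theorem~\ref{IntThm} applies. Suppose that the $S$-integral preperiodic points are Zariski dense. All preperiodic points are defined over a countable algebraically closed field, and so is the Zariski closure of any set of them. A diagonal argument therefore gives a generic sequence $(P_m)$ of $S$-integral preperiodic points. Then $I_S(P_m,D)=0$ for all $m$, and Theorem~\ref{IntThm} gives $\hhat(D)=0$, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{IhCor}]
(a) Let $D$ be the diagonal of $\PP^1\times\PP^1$, and let $\Lbar_i$ be $\mathcal O(1)$ with the canonical metric of $f_i$. Since $\Lbar_i^2=0$, we have
\begin{equation*}
\hhat(D)=\tfrac12(\Lbar_1+\Lbar_2)^2=-\tfrac12(\Lbar_1-\Lbar_2)^2.
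\end{equation*}
This is the dynamical pairing of Petsche--Szpiro--Tucker \cite{PST}. It is half the sum, over all places, of the energy of the difference of the two canonical measures. Each energy is nonnegative and vanishes only if the measures agree \cite{FRL}. Thus $\hhat(D)>0$, and Theorem~\ref{IhThm} applies.

(b) Apply Theorem~\ref{IhThm} to the divisor formed by the conjugates of $\alpha$. For the last assertion, Baker \cite{Baker} showed that when $f_1$ is not isotrivial, every point of canonical height zero is preperiodic.

(c) By the geometric Bogomolov conjecture for divisors, proved by Yamaki \cite{Yamaki}, a non-special component has positive canonical height. So $\hhat(D)>0$, and Theorem~\ref{IhThm} applies.
\end{proof}

\end{document}
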